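# Curvature binds at every coupling: leaky, soft and hard-wall layers as Dirac domain walls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an attractive δ-interaction on a locally deformed plane in $\mathbb R^3$ has a bound state for every coupling strength. This answers a question of Exner and of Exner, Kondej and Lotoreichik. More generally, every non-planar surface whose two sides open faster than logarithmically pushes the spectrum strictly below the planar threshold, both for δ-interactions and for symmetric potential wells. We also prove that every non-overlapping Dirichlet layer about a complete, non-compact, non-planar surface has spectrum below the planar threshold. This settles the case of positive total curvature left open by Duclos, Exner and Krejčiřík. The proofs treat each Hamiltonian as the scalar part of the square of a Dirac operator whose mass changes sign.

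## 1. Introduction

### Previous results

**Leaky and soft layers.** If $\Sigma\subset\mathbb R^3$ is a plane, the spectrum of $-\Delta-\alpha\delta_\Sigma$ starts at $-\alpha^2/4$. Exner [E, §7.5] asked whether curvature creates a bound state for a fixed $\alpha>0$. Bound states are known to exist in these cases:

- for sufficiently large $\alpha$ (Exner–Kondej [EK]);
- for sufficiently small compactly supported graphical deformations (Exner–Kondej–Lotoreichik [EKL]);
- for conical surfaces [BEL, OP, EKP];
- for surfaces with certain rotationally symmetric ends (Krejčiřík–Kříž [KK]).

The papers [EKP, KK] also treat potential wells. The case of a locally deformed plane and arbitrary $\alpha$ is singled out in [EKL] as "open and challenging".

**Hard-wall layers.** Consider the Dirichlet layer of half-width $a$ about a non-planar surface whose curvatures vanish at infinity and whose Gauss curvature $K$ is integrable. Duclos–Exner–Krejčiřík [DEK] and Carron–Exner–Krejčiřík [CEK] found an eigenvalue below $(\pi/2a)^2$ when $\int K\le0$. When $\int K>0$ they needed thinness, symmetry, or a condition on the gradient of the mean curvature. Lu–Rowlett [LR] treated $K\ge0$ and thin layers over parabolic surfaces. The general case, raised in [DEK], is Question 1.1 in [LR].

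### New results

In Theorem 1, a *surface* is a closed connected set $\Sigma\subset\mathbb R^3$ that is locally a Lipschitz graph and satisfies $\operatorname{area}(\Sigma\cap B_r(x))\le Cr^2$ for all $x$ and all $r\le1$. Its complement has two components $\Omega_\pm$. We call $\Sigma$ *wide* if there are continuous curves $\gamma_\pm:[0,\infty)\to\Omega_\pm$ with
$$|\gamma_\pm(t)|\to\infty,\qquad \frac{\operatorname{dist}(\gamma_\pm(t),\Sigma)}{\log|\gamma_\pm(t)|}\to\infty .$$
It suffices that each side contain a solid cone or paraboloid. Locally deformed planes of any genus are wide, and so are all entire Lipschitz graphs.

**Theorem 1.** *Let $\Sigma$ be a wide surface that is not a plane.*

**(L)** *For every $\alpha>0$, $\ \inf\operatorname{spec}(-\Delta-\alpha\delta_\Sigma)<-\alpha^2/4$.*

**(S)** *Let $V:[0,\infty)\to\mathbb R$ be bounded, nondecreasing and not a.e. constant. Let $E_V$ be the lowest eigenvalue of $-d^2/dt^2+V(|t|)$ on $\mathbb R$. Then*
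$$\inf\operatorname{spec}\big(-\Delta+V(\operatorname{dist}(\cdot,\Sigma))\big)<E_V .$$

**Theorem 2 (D).** *Let $\Omega\subset\mathbb R^3$ be open and connected. Suppose its complement is the union of two closed sets $F_\pm$ at distance at least $2a>0$, each having an unbounded connected component. Then the bottom of the Dirichlet spectrum of $\Omega$ is strictly less than $(\pi/2a)^2$, unless $\Omega$ is a slab of width $2a$.*

**Corollary 3.**

1. *If a surface $\Sigma$ agrees with a plane outside a compact set but is not a plane, both operators of Theorem 1 have a discrete eigenvalue below the essential spectrum, for all $\alpha$ and $V$.*
2. *Let $\Sigma$ be a connected, complete, non-compact, oriented $C^2$ surface, not a plane, whose principal curvatures satisfy $a\sup|k_i|<1$. Suppose $\Phi(p,t)=p+tn(p)$ is injective on $\Sigma\times(-a,a)$. Then the Dirichlet Laplacian on the image of $\Phi$ has spectrum below $(\pi/2a)^2$. If the $k_i$ vanish at infinity, it has a discrete eigenvalue there.*

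Part 2 needs no sign or integrability condition on $K$.

### Method and credit

The starting point is the paper of Bal, Hoskins, Quinn and Rachh [BHQR] on planar Dirac operators whose mass jumps from $-m$ to $m$. They square the operator to obtain a singular Klein–Gordon waveguide. They solve the curved problem by inverting the flat one, with its surface wave split off explicitly, and treating the deformation as a compact perturbation.

In §3 we run this scheme in three dimensions at zero energy. The resulting spinor serves as a trial function, in the spirit of Witten's proof of the positive mass theorem. This alone answers the question of [EKL].

For general geometry there is no flat reference operator. In §§4–5 we keep the Dirac mass and use it as a prescribed mean curvature. This passage is familiar in scalar curvature geometry. We borrow Gromov's μ-bubbles [G], in weighted form [CL, HKKZ], and Zhu's idea of localising the error made by a barrier [Z]. We also use Bourguignon's device of obtaining rigidity by varying the metric, here applied to a Perelman-type functional.

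Hirsch, Kazaras, Khuri and Zhang [HKKZ] proved the sharp spectral width inequality for bands with a compact cross-section, such as a torus. Our cross-sections are non-compact and have no prescribed asymptotics.

### Quoted results

We use the standard compactness and regularity theory for minimisers of perimeter plus a smooth volume term [M, CL], and the following facts.

**(F1)** If $U$ is locally bounded on a connected open set and $-\Delta_g+U\ge0$ on test functions, then $\Delta_gu=Uu$ has a positive solution (Allegretto–Piepenbrink; see [FS]).

**(F2)** If $\int_{B_r(y)}|U|\le Cr^2$ for all balls in $B_{2\rho}(x)$, then positive solutions of $\Delta u=Uu$ satisfy Harnack's inequality on $B_\rho(x)$, with a constant depending only on $C$ and $\rho$ [AS].

**(F3)** Let $S$ be a complete, connected, non-compact, oriented Riemannian surface. If $-\Delta_S+\frac12K+\Psi\ge0$, with $\Psi\in L^1_{\rm loc}$ and $\Psi_+\in L^1$, then $\Psi\in L^1$ and $S$ has at most quadratic area growth [BC, Theorem 1.1].

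**(F4)** If such an $S$ is isometrically immersed in $\mathbb R^3$ with square-integrable second fundamental form, then $\int K\in4\pi\mathbb Z$ [W]. Cohn-Vossen's inequality $\int K\le2\pi\chi(S)\le2\pi$ then gives $\int K\le0$.

**(F5)** If $S\subset\mathbb R^3$ is smooth and properly embedded and $x\in S$, then $\int_{S\cap B_1(x)}(1+H^2)\ge c$, with $c>0$ universal [S, §1].

## 2. The three models as domain walls

In each model let $q$ be the quadratic form of the operator minus its planar threshold, defined on $C_c^\infty(X)$. Here $X=\mathbb R^3$ in (L) and (S), and $X=\Omega$ in (D). **We must show that $q\ge0$ forces flatness.** We first define a 1-Lipschitz function $h$ and a mass $M$.

**(L)** Let $h$ be the signed distance to $\Sigma$, positive in $\Omega_+$. Put $m=\alpha/2$ and $M=m\operatorname{sgn}h$. Then $\nabla M=2m\,n\,\delta_\Sigma$, where $n$ points into $\Omega_+$.

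**(S)** Take the same $h$. Let $\phi>0$ be the even one-dimensional ground state, and put $m=(V(\infty)-E_V)^{1/2}>0$. The odd function $W=-\phi'/\phi$ solves
$$W^2-W'=V(|t|)-E_V .$$
The function $P=W'\phi^2=\phi'^2-(V-E_V)\phi^2$ tends to $0$ at infinity and satisfies $dP=-\phi^2dV\le0$ on $(0,\infty)$. Hence $P\ge0$, and $P>0$ near $0$ because $W\not\equiv0$. So $W$ is nondecreasing and vanishes only at $0$.

It is also bounded, since otherwise the Riccati equation would force blow-up in finite time. Therefore $W\to m$ and $W'\to0$ at $+\infty$. Put $M=W(h)$.

**(D)** Let $d_\pm=\operatorname{dist}(\cdot,F_\pm)$, $k=\pi/2a$, and
$$h=\tfrac12\big(\min(d_-,2a)-\min(d_+,2a)\big),\qquad M=k\tan(kh).$$
Then $h=\pm a$ on $F_\pm$, $|h|<a$ on $\Omega$, and $|\nabla M|\le M^2+k^2$.

For a smooth metric $g$ with scalar curvature $R_g$, set
$$Q_g(f)=\int_X\Big(|\nabla f|_g^2+\big(\tfrac14R_g+M^2-|\nabla M|_g\big)f^2\Big)dv_g .$$
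This is the scalar form that the Lichnerowicz formula associates with a Dirac operator of mass $M$. For the Euclidean metric $g_0$,
$$Q_{g_0}=q\ \text{ in (L) and (S)},\qquad Q_{g_0}(f)=q(f)+\int(M^2+k^2-|\nabla M|)f^2\ \text{ in (D)}.\tag{1}$$

**Lemma 4.** *If $q\ge0$, the Euler–Lagrange equation of $q$ has a solution $u\in H^1_{\rm loc}(X)$ that lies locally between positive constants. For $f\in C_c^\infty(X)$,*
$$q(f)=\int u^2|\nabla(f/u)|^2 .\tag{2}$$

*Proof.* In (S) and (D), existence is (F1). In (L), average the inequality $q\ge0$ over translations against a mollifier $\rho_\varepsilon$. This gives $-\Delta+m^2-2m\rho_\varepsilon*\delta_\Sigma\ge0$. Take positive solutions with $u_\varepsilon(0)=1$.

By (F2) these lie locally between positive constants independent of $\varepsilon$. By Caccioppoli's inequality they are bounded in $H^1_{\rm loc}$. A weak limit solves the equation, by local compactness of the trace.

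In all cases, testing the equation with $f^2/u$ gives (2). ∎

## 3. Locally deformed planes: the Dirac argument

We prove Theorem 1(L) when $\Sigma$ agrees with $\{z=0\}$ outside a ball $B$. Write $x=(x',z)$. After labelling the sides, $M=M_0:=m\operatorname{sgn}z$ outside $B$.

Let $\sigma_j$ be the Pauli matrices, and put $D=\sigma\cdot\nabla+M$ and $D_0=\sigma\cdot\nabla+M_0$. For $\psi\in H^1(\mathbb R^3;\mathbb C^2)$, integration by parts gives
$$\begin{aligned}\|D\psi\|^2&=\|\nabla\psi\|^2+m^2\|\psi\|^2-2m\int_\Sigma\langle\psi,(\sigma\cdot n)\psi\rangle\\&=q(\psi)+m\int_\Sigma|\psi-(\sigma\cdot n)\psi|^2 ,\end{aligned}\tag{3}$$
where $q$ acts componentwise.

**Inverting the flat wall.** Put $\psi_0=e^{-m|z|}(1,0)^T$ and $\psi_1=e^{-m|z|}(0,1)^T$. Let $\Pi_j$ be the orthogonal projection onto $\psi_j$ in the variable $z$. Direct calculation gives
$$D_0\big(b(x')\psi_0\big)=\big((\partial_1+i\partial_2)b\big)\psi_1,\qquad D_0\Pi_0=\Pi_1D_0 .$$
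The operators $-\partial_z^2+m^2\mp2m\delta$ have spectra $\{0\}\cup[m^2,\infty)$ and $[m^2,\infty)$. So the first line of (3) gives $\|D_0\psi\|\ge m\|\psi\|$ on $H^1\cap\ker\Pi_0$. Likewise $\|D_0^*\psi\|\ge m\|\psi\|$ on $H^1\cap\ker\Pi_1$. Hence $D_0:H^1\cap\ker\Pi_0\to L^2\cap\ker\Pi_1$ is an isomorphism.

For $f\in L^2(B)$ write $f=b(x')\psi_1+f^\perp$ with $\Pi_1f^\perp=0$, and set
$$\mathcal Rf=\Big(b*\frac1{2\pi(x_1+ix_2)}\Big)\psi_0+D_0^{-1}f^\perp .$$
Then $D_0\mathcal Rf=f$. Since $b$ has compact support, its Cauchy transform lies in $H^1_{\rm loc}$ and is $O(1/|x'|)$ at infinity. Thus $\mathcal R$ is bounded from $L^2(B)$ to $H^1(B)$, and is compact on $L^2(B)$.

**A zero mode of the curved wall.** Consider the equation
$$\psi+\mathcal R(M-M_0)\psi=c\,\psi_0\quad\text{in }L^2(B).$$
By the Fredholm alternative, either it has a solution with $c=1$, or it has a nonzero solution with $c=0$. In both cases $\psi\ne0$.

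Extend $\psi$ to $\mathbb R^3$ as $c\psi_0-\mathcal R(M-M_0)\psi$. Then $D\psi=0$. Moreover $\psi=\beta(x')\psi_0+\psi'$, where $\psi'\in H^1$ and $\beta\in H^1_{\rm loc}$ is bounded outside a disc.

**Conclusion.** Choose logarithmic cutoffs $\chi_j\in C_c^\infty(\mathbb R^2)$, equal to $1$ for $|x'|\le j$, with $\|\nabla\chi_j\|_{L^2(\mathbb R^2)}+\|\nabla\chi_j\|_\infty\to0$. Then $\chi_j\psi\in H^1$ and
$$\|D(\chi_j\psi)\|=\big\||\nabla\chi_j|\psi\big\|\to0 .$$

Suppose $q\ge0$. By lower semicontinuity, (2) holds on $H^1$ with "$\ge$". So (3) forces $\nabla(\psi/u)=0$ in $\mathbb R^3$ and $(\sigma\cdot n)\psi=\psi$ on $\Sigma$.

Thus $\psi=u\xi$ for a constant spinor $\xi\ne0$, and $(\sigma\cdot n)\xi=\xi$. It follows that $n=\langle\xi,\sigma\xi\rangle/|\xi|^2$ is constant. Then $M$ is a monotone function of $n\cdot x$, and $\Sigma$ is a plane. ∎

## 4. A domain wall is never subcritical

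Call a form $Q$ *subcritical* if for each compact $\mathcal K\subset X$ there is $c>0$ such that $Q(f)\ge c\int_{\mathcal K}f^2$ for all $f\in C_c^\infty(X)$. The next statement replaces the zero mode of §3.

**Proposition 5.** *In any of the three models, let $B_*\subset X$ be a closed ball, disjoint from $\Sigma$ in case (L). If $g=g_0$ outside $B_*$, then $Q_g$ is not subcritical.*

Assume that $Q_g$ is subcritical. We derive a contradiction in five steps. Gradients, areas and curvatures refer to $g$, while balls and distances are Euclidean.

### Step 1. Smoothing the mass

First, $Q_g$ controls local $H^1$ norms. Given $\mathcal K$, take smooth $\theta_1,\theta_2$ with $\theta_1^2+\theta_2^2=1$, where $\theta_1\in C_c^\infty(X)$ equals $1$ near $\mathcal K$. Then
$$Q_g(f)=Q_g(\theta_1f)+Q_g(\theta_2f)-\int(|\nabla\theta_1|^2+|\nabla\theta_2|^2)f^2\ge c\|\theta_1f\|_{H^1}^2-C\int_{\operatorname{supp}\theta_1}f^2 .$$
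The last integral is at most $CQ_g(f)$, so $Q_g(f)\ge c_{\mathcal K}\|f\|^2_{H^1(\mathcal K)}$.

Take a locally finite smooth partition of unity $(\chi_i)_{i\ge1}$ on $X$, with $\chi_i$ supported in the interior of a closed ball $\mathcal K_i\subset X$. In (L), take lattice translates of one function. Let $\rho_i$ be even mollifiers at small scales $\varepsilon_i<1$, and put $N=\sum\chi_i(\rho_i*M)$. Then
$$\nabla N=\sum\chi_i(\rho_i*\nabla M)+\sum(\rho_i*M-M)\nabla\chi_i .\tag{4}$$

Replacing $M$ by $N$ lowers $Q_g(f)$ by at most $\sum\eta_i\|f\|^2_{H^1(\mathcal K_i)}$, where $\eta_i\to0$ as $\varepsilon_i\to0$. Indeed, the terms involving $\rho_i*M-M$ tend to $0$ in $L^{3/2}(\mathcal K_i)$, so Sobolev's inequality applies. In (S) and (D) the same holds for $\rho_i*\nabla M-\nabla M$.

In (L), $N=M$ near $B_*$ for small $\varepsilon_i$. With $\mu=2m\delta_\Sigma$ and $F=\chi_if^2$, the remaining term is
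$$\int F\,d(\rho_i*\mu-\mu)=\int(\rho_i*F-F)\,d\mu .$$
For $\|f\|_{H^1(\mathcal K_i)}\le1$, the functions $\rho_i*F-F$ are bounded in $W^{1,3/2}$ and tend to $0$ in $L^{3/2}$ uniformly in $f$. By compactness of the trace, this term also tends to $0$ uniformly.

Choose the $\varepsilon_i$ so that $\eta_i\le2^{-i-1}c_{\mathcal K_i}$. The form with mass $N$ is then at least $Q_g/2$. So it dominates $2\int sf^2$ for some smooth $s$ with $0<s\le1$.

Put $U_0=\frac14R_g+N^2-|\nabla N|$ and choose a smooth $U$ with $U_0-2s\le U\le U_0-s$. By (F1) there is a smooth $v>0$ on $X$ with
$$\Delta_gv=Uv .$$

In (S) and (D), $M$ is continuous. So by (4) we may also arrange that $|N-M|\le\eta$ and $|\nabla N|\le\Lambda+\eta$, for any fixed $\eta>0$ and any continuous $\Lambda\ge|\nabla M|$ outside $B_*$. We take $\eta$ small. In (D) we take $\Lambda=M^2+k^2$, and in (S) we take $\Lambda$ bounded and tending to $0$ as $|h|\to\infty$.

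### Step 2. Making the mass blow up

Define a smooth weight $Y\ge0$ on $X$. In (D), put
$$Y=(1+|x|^2)^{-2}(1+N^2)^{1/8}.$$
This tends to $\infty$ at every point of $\partial\Omega$. In (L) and (S), put
$$Y=(\ell^2+|x|^2)^{-2}\,\vartheta(h_1),\qquad\ell=12/m .$$
Here $h_1$ is a smooth Euclidean 1-Lipschitz function with $|h_1-h|\le1$. The function $\vartheta\ge0$ is smooth, vanishes on $[-2,2]$, and equals $e^{|t|/\ell}$ for $|t|\ge3$.

Let $\mathcal C=\{|h|\le T\}\supset B_*$, with $T$ large in (L) and (S), and $T<a$ close to $a$ in (D). The following hold.

**(a)** Outside $\mathcal C$, the function $N$ has the sign of $h$, and
$$|N|\ge m_0>0,\qquad|\nabla N|\le\tfrac54N^2,\qquad|\nabla\log Y|\le\tfrac12|N| .$$
In (L) and (S) we have $|N|\ge m/2$ and $|\nabla\log Y|\le3/\ell=m/4$. In (D), $|N|$ is large and $|\nabla\log Y|\le2+\frac5{16}|N|$.

**(b)** For some $r_0>0$, the closed $2r_0$-neighbourhood $\mathcal C'$ of $\mathcal C$ lies in $X$. On it,
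$$|N|\le C,\qquad Y+|\nabla Y|+Y|\nabla N|\le C(1+|x|)^{-4},\qquad\int_{B_r(y)}|U|\le Cr^2\ \text{ for }B_r(y)\subset\mathcal C' ,\ r\le1 .$$
In (S) and (D), $\nabla N$ is bounded on $\mathcal C'$. In (L), $Y$ vanishes wherever $\nabla N\neq0$, and the last bound follows from (4) and the area bound for $\Sigma$.

From now on $\delta>0$ is so small that $\delta Y\le\frac14$ on $\mathcal C'$. **The constants $c,C,c_1,C_1$ below do not depend on $\delta$.** On $X_\delta=\{x\in X:\delta Y<1\}$ put
$$\lambda=(1-\delta Y)^{-1},\qquad N_\delta=\lambda N .$$
Outside $\mathcal C$ we have $\nabla\lambda=\lambda(\lambda-1)\nabla\log Y$. So (a) gives
$$\begin{aligned}(N_\delta^2-|\nabla N_\delta|)-(N^2-|\nabla N|)&\ge(\lambda-1)\big[(\lambda+1)N^2-|\nabla N|-\lambda|N||\nabla\log Y|\big]\\&\ge\tfrac14m_0^2\,\delta Y .\end{aligned}$$
On $\mathcal C$ the left side is at least $-C\delta(Y|\nabla N|+|N||\nabla Y|)$. Using (b), we obtain on all of $X_\delta$
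$$e:=\tfrac14R_g+N_\delta^2-|\nabla N_\delta|-U\ \ge\ s+c\,\delta Y-C\delta(1+|x|)^{-4}\mathbf 1_{\mathcal C}.\tag{5}$$

The complement of $X_\delta$ in $\mathbb R^3$ is the disjoint union of the closed sets
$$Z_\pm=\{x\in X:\ \delta Y\ge1,\ \pm h>0\}\cup F_\pm ,$$
where $F_\pm=\emptyset$ in (L) and (S). In (D), $F_\pm$ lies in the interior of $Z_\pm$.

Fix a curve $\gamma$, independent of $\delta$. In (L) and (S), it consists of $\gamma_-$, $\gamma_+$ and a segment joining their initial points. Wideness gives $Y\to\infty$ at infinity in its unit neighbourhood. In (D), it is a segment joining unbounded components of $F_-$ and $F_+$. In every case:

**(c)** $\gamma$ contains points $p_\pm$ that lie in unbounded connected subsets of $Z_\pm$.

**(d)** For each $L$, the set $\{x\in X:\operatorname{dist}(x,\gamma)\le1,\ Y(x)\le L\}$ is compact.

### Step 3. A separating μ-bubble

Let $\hat v$ be a smooth positive function on $\mathbb R^3$ that equals $v$ near $\overline{X_\delta}$. Every $x\in Z_\pm$ is the centre of a small closed ball, of radius $r$, contained in $\{\delta Y>\frac12,\ \pm h>0\}\cup F_\pm$, such that
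$$\pm N_\delta>\frac3{2r}+|\nabla\log\hat v|\tag{6}$$
on the part of the ball in $X_\delta$. At interior points of $Z_\pm$ this is vacuous. At boundary points $\delta Y(x)=1$, so (a) gives $1-\delta Y\le(\frac12|N(x)|+o(1))r$ on the ball. Hence $\pm N_\delta\ge(2-o(1))/r$, which proves (6).

Cover $Z_+\cup Z_-$ by a locally finite family of the corresponding open balls $B_j$. Interpolate between $N_\delta$ and a sufficiently large function of the appropriate sign. This gives a smooth $\hat N$ on $\mathbb R^3$ that satisfies (6) throughout each $B_j$ and equals $N_\delta$ near $\mathbb R^3\setminus\bigcup B_j$.

Consider
$$\mathcal F(G)=\int_{\partial^*G}\hat v^2+2\int_G\hat N\hat v^2 .$$
Minimise it over finite-perimeter subsets of $B_n(0)$ and let $n\to\infty$. A subsequence of minimisers converges to a set $G$ that minimises $\mathcal F$ under all compactly supported changes. In dimension three, $\partial G$ is smooth and properly embedded.

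On a ball $B_j=B_r(x_j)$ the metric is Euclidean. Put $\Xi=(x-x_j)/r$. Since $|\Xi|\le1$ and $\Xi$ is the outer normal on $\partial B_j$, the divergence theorem gives
$$\mathcal F(G)-\mathcal F(G\setminus B_j)\ge\int_{G\cap B_j}\big(2\hat N\hat v^2-\operatorname{div}(\hat v^2\Xi)\big),$$
where the difference is computed locally. If $x_j\in Z_+$, the integrand is positive by (6), so $G$ misses $B_j$. Symmetrically, $G\supset B_j$ if $x_j\in Z_-$. Therefore $\partial G\subset X_\delta$ separates $Z_-$ from $Z_+$, and $\hat N=N_\delta$, $\hat v=v$ near $\partial G$.

For $x\in\mathcal C$, compare $G$ with $G\setminus B_{r_0}(x)$. By (b) and (F2), $\sup v/\inf v$ is uniformly bounded on these balls. (For centres near $B_*$ this follows from continuity.) Hence $\operatorname{area}(\partial G\cap B_{r_0}(x))\le C$. Since $(1+|x|)^{-4}$ is integrable in $\mathbb R^3$,
$$\int_{\partial G\cap\mathcal C}(1+|x|)^{-4}\le C .\tag{7}$$

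A generic path from $p_-$ to $p_+$ crosses $\partial G$ an odd number of times. So some component $S$ of $\partial G$ separates $p_-$ from $p_+$. It meets $\gamma$ at a point $x_\delta$. By (c), both sides of $S$ are unbounded, so **$S$ is non-compact**. Being properly embedded, it is complete and orientable.

### Step 4. Stability

Let $\nu$ be the outer normal of $G$. Let $A$, $H=\operatorname{div}_S\nu$ and $K$ be the second fundamental form, mean curvature and Gauss curvature of $S$. Put $\omega=\log v$.

The first variation of $\mathcal F$ gives $H+2\omega_\nu+2N_\delta=0$. The second gives, for $\zeta\in C_c^\infty(S)$,
$$0\le\int_Sv^2\Big(|\nabla_S\zeta|^2+\big(2\nabla^2\omega(\nu,\nu)+2\partial_\nu N_\delta-|A|^2-\operatorname{Ric}(\nu,\nu)\big)\zeta^2\Big).$$
The equation for $v$, the first variation and the Gauss equation give, respectively,
$$\begin{aligned}\nabla^2\omega(\nu,\nu)&=U-|\nabla_S\omega|^2-\Delta_S\omega-(\omega_\nu^2+H\omega_\nu),\\ \omega_\nu^2+H\omega_\nu&=N_\delta^2-\tfrac14H^2,\\ \operatorname{Ric}(\nu,\nu)+|A|^2-\tfrac12H^2&=\tfrac12R_g-K+\tfrac12|A|^2 .\end{aligned}$$

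Put $\zeta=\varphi/v$ and integrate the term $\Delta_S\omega$ by parts. The terms containing tangential gradients add up to
$$|\nabla_S\varphi|^2+2\varphi\nabla_S\varphi\cdot\nabla_S\omega-\varphi^2|\nabla_S\omega|^2\le2|\nabla_S\varphi|^2 .$$
Since $\partial_\nu N_\delta\le|\nabla N_\delta|$, we conclude that
$$\int_S\big(\tfrac14|A|^2+e\big)\varphi^2\le\int_S\big(|\nabla_S\varphi|^2+\tfrac12K\varphi^2\big).\tag{8}$$

### Step 5. The contradiction

By (5) and (7), the negative part of $e$ is integrable on $S$. Apply (F3) to (8) with $\Psi=-\frac14|A|^2-e$. It follows that $|A|^2$ and $e$ are integrable and that $S$ has at most quadratic area growth.

The metrics induced on $S$ by $g$ and $g_0$ agree outside a compact set. By Gauss–Bonnet they have the same total curvature. So (F4) gives $\int_SK\le0$.

Quadratic area growth provides cutoffs $0\le\varphi_j\le1$ with $\varphi_j\to1$ and $\int|\nabla_S\varphi_j|^2\to0$. Then (8) gives $\int_S(\frac14|A|^2+e)\le0$. By (5) and (7),
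$$\int_S|A|^2\le C\delta,\qquad\int_Ss\le C\delta,\qquad\int_SY\le C_1 .\tag{9}$$

The Euclidean mean curvature of $S$ is bounded in absolute value by $C(1+|A|)$. For small $\delta$, (F5) and the first bound in (9) therefore give $\operatorname{area}(S\cap B_1(x_\delta))\ge c_1>0$.

By the third bound, a part of $S\cap B_1(x_\delta)$ of area at least $c_1/2$ lies in $\{Y\le2C_1/c_1\}$. By (d), this part lies in a compact subset of $X$ that does not depend on $\delta$. On that set $s$ has a positive minimum. Hence $\int_Ss\ge c>0$, which contradicts (9) as $\delta\to0$. This proves Proposition 5. ∎

## 5. Proof of Theorems 1 and 2

Assume $q\ge0$. Let $u$ be given by Lemma 4 and put $w=\log u$. All derivatives in this section are Euclidean.

In (D), suppose the nonnegative function $M^2+k^2-|\nabla M|$ is not a.e. zero. Then (1), (2) and Poincaré's inequality make $Q_{g_0}$ subcritical, contrary to Proposition 5. So $Q_{g_0}=q$ in all three models, and
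$$\Delta u=(M^2-|\nabla M|)u .\tag{10}$$
Let $X'=\mathbb R^3\setminus\Sigma$ in (L), and $X'=X$ otherwise. Then $u\in W^{2,p}_{\rm loc}(X')$ for all finite $p$, so $u\in C^1(X')$. Write $\nabla M=|\nabla M|\,\mathbf n$ with $|\mathbf n|=1$.

**Lemma 6.** *Almost everywhere in $X'$,*
$$\nabla^2w=-|\nabla M|\,\mathbf n\otimes\mathbf n,\qquad|\nabla w|=|M| .\tag{11}$$

*Proof.* Let $\tau$ be a smooth symmetric tensor supported in a closed ball $B_*\subset X'$, and put $g_t=g_0+t\tau$. Then
$$Q_{g_t}(f)=q(f)+t\,b(f)+O(t^2)\|f\|^2_{H^1(B_*)},$$
where $b$ is a bounded quadratic form on $H^1(B_*)$.

The first variations of $R_g$, $|\nabla M|_g$ and $dv_g$ are $\partial_i\partial_j\tau_{ij}-\Delta\operatorname{tr}\tau$, $-\frac12|\nabla M|\tau(\mathbf n,\mathbf n)$ and $\frac12\operatorname{tr}\tau\,dx$. After integration by parts, the terms in $b(u)$ containing $\operatorname{tr}\tau$ cancel by (10). What remains is
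$$\begin{aligned}b(u)&=\int\tau_{ij}\Big(-u_iu_j+\tfrac14(u^2)_{ij}+\tfrac12|\nabla M|u^2\mathbf n_i\mathbf n_j\Big)\\&=\frac12\int u^2\big\langle\tau,\ \nabla^2w+|\nabla M|\,\mathbf n\otimes\mathbf n\big\rangle .\end{aligned}$$

Suppose $b(u)\ne0$. Changing the sign of $\tau$ if necessary, assume $b(u)>0$. Write $f=u\varphi$, and let $\bar\varphi$ be the mean of $\varphi$ on $B_*$. The inequalities of Poincaré and Young give
$$b(f)\ge\tfrac34b(u)\bar\varphi^2-C\int_{B_*}|\nabla\varphi|^2,\qquad\|f\|^2_{H^1(B_*)}\le C\bar\varphi^2+C\int_{B_*}|\nabla\varphi|^2 .$$
By (2), for small $t>0$,
$$Q_{g_t}(f)\ge\frac12\int_Xu^2|\nabla\varphi|^2+\frac t2\,b(u)\,\bar\varphi^2 .$$
Since $X$ is connected, Poincaré's inequality makes $Q_{g_t}$ subcritical. This contradicts Proposition 5.

So $b(u)=0$ for every $\tau$, which is the first identity. Its trace is $\Delta w=-|\nabla M|$. By (10), $\Delta w+|\nabla w|^2=M^2-|\nabla M|$, and the second identity follows. ∎

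**Case (L).** By (11), $w$ equals an affine function $w_\pm$ on $\Omega_\pm$. These two functions agree on $\Sigma$, because $u\in H^1_{\rm loc}$. They are not identical, since otherwise $u$ would be smooth, contrary to $-\Delta u+m^2u=2mu\,\delta_\Sigma$. So $\Sigma$ lies in a plane. As $\Sigma$ separates $\mathbb R^3$, it is the whole plane.

**Case (S).** By (11), $w$ is a concave $C^1$ function whose critical set is $\{M=0\}=\Sigma$. So $\Sigma$ is convex. It has empty interior, so it lies in a plane. As before, it is the whole plane.

**Case (D).** Here $u$ is real analytic. Choose a ball on which $h>0$. On it $M=|\nabla w|>0$, so $M$ and $h$ are smooth and $\mathbf n=\nabla h$.

Differentiating $|\nabla w|^2=M^2$ and using (11) gives $\mathbf n\cdot\nabla w=-M$. Hence $\nabla w=-M\nabla h$. Differentiating again and comparing with (11) gives $\nabla^2h=0$. After a rigid motion, $h=z$ and $u=c\cos kz$ on the ball.

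By analyticity, $u=c\cos kz$ throughout $\Omega$. Since $u>0$ and $\Omega$ is connected, $\Omega\subset\{|z|<a\}$. Finally, $k|\tan kz|=|\nabla w|=|M|$ blows up at every point of $\partial\Omega$. So $\partial\Omega\subset\{|z|=a\}$, and $\Omega$ is the slab. ∎

## 6. Bound states, and the scope of the results

**Proof of Corollary 3.**

(1) The quadratic form differs from the planar one by a form that is compact on $H^1(\mathbb R^3)$. In (L) this is compactness of the trace on bounded pieces of surface. In (S) the difference of the potentials is bounded and vanishes at infinity. So the essential spectrum starts at the planar threshold, and Theorem 1 gives an eigenvalue below it.

(2) Let $\Omega$ be the layer. The normal coordinate $t$ satisfies $|\nabla t|=1$ on $\Omega$. By completeness of $\Sigma$, any segment of length less than $a$ that starts on $\Sigma$ lifts through $\Phi$, and so stays in $\Omega$. It follows that $\Sigma$ is closed in $\mathbb R^3$, and hence unbounded.

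Nearest-point projection and injectivity of $\Phi$ now show that $t$ is the signed distance $d$ to $\Sigma$, and that $\Omega=\{|d|<a\}$. The closed sets $F_\pm=\{\pm d\ge a\}$ are at distance at least $2a$. They contain the unbounded connected sets $\Phi(\Sigma\times\{\pm a\})$. Since $\Sigma$ is not a plane, $\Omega$ is not a slab of width $2a$, so Theorem 2 applies.

If the curvatures vanish at infinity, the Jacobian of $\Phi$ tends to $1$. The one-dimensional Poincaré inequality in $t$ then shows that the essential spectrum lies in $[(\pi/2a)^2,\infty)$, as in [DEK, CEK, LR]. ∎

**Scope.**

- Unboundedness is needed in Theorem 2. Every spherical shell of width $2a$ has first eigenvalue exactly $(\pi/2a)^2$.
- Some width condition is needed in Theorem 1. For fixed $\alpha$, the spectrum for a sufficiently thin circular cylinder starts above $-\alpha^2/4$. We do not know whether wideness can be weakened to $\operatorname{dist}(\gamma_\pm(t),\Sigma)\to\infty$.
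- Theorem 1(L) fails in dimensions four and higher, where circular cones do not bind [LO].
- As in [DEK, CEK], our hard-wall layers do not overlap themselves. The immersed layers also allowed in [LR] are not treated here.

## References

[AS] M. Aizenman, B. Simon, *Brownian motion and Harnack inequality for Schrödinger operators*, Comm. Pure Appl. Math. 35 (1982).

[BC] P. Bérard, P. Castillon, *Inverse spectral positivity for surfaces*, Rev. Mat. Iberoam. 30 (2014).

[BEL] J. Behrndt, P. Exner, V. Lotoreichik, *Schrödinger operators with δ-interactions supported on conical surfaces*, J. Phys. A 47 (2014).

[BHQR] G. Bal, J. Hoskins, S. Quinn, M. Rachh, *Integral formulation of Dirac singular waveguides*, arXiv:2312.16701.

[CEK] G. Carron, P. Exner, D. Krejčiřík, *Topologically nontrivial quantum layers*, J. Math. Phys. 45 (2004).

[CL] O. Chodosh, C. Li, *Generalized soap bubbles and the topology of manifolds with positive scalar curvature*, Ann. of Math. 199 (2024).

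[DEK] P. Duclos, P. Exner, D. Krejčiřík, *Bound states in curved quantum layers*, Comm. Math. Phys. 223 (2001).

[E] P. Exner, *Leaky quantum graphs: a review*, Proc. Sympos. Pure Math. 77 (2008).

[EK] P. Exner, S. Kondej, *Bound states due to a strong δ interaction supported by a curved surface*, J. Phys. A 36 (2003).

[EKL] P. Exner, S. Kondej, V. Lotoreichik, *Asymptotics of the bound state induced by δ-interaction supported on a weakly deformed plane*, J. Math. Phys. 59 (2018).

[EKP] S. Egger, J. Kerner, K. Pankrashkin, *Discrete spectrum of Schrödinger operators with potentials concentrated near conical surfaces*, Lett. Math. Phys. 110 (2020).

[FS] D. Fischer-Colbrie, R. Schoen, *The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature*, Comm. Pure Appl. Math. 33 (1980).

[G] M. Gromov, *Four lectures on scalar curvature*, arXiv:1908.10612.

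[HKKZ] S. Hirsch, D. Kazaras, M. Khuri, Y. Zhang, *Spectral torical band inequalities and generalizations of the Schoen–Yau black hole existence theorem*, arXiv:2301.08270.

[KK] D. Krejčiřík, J. Kříž, *Bound states in soft quantum layers*, arXiv:2205.04919.

[LO] V. Lotoreichik, T. Ourmières-Bonafos, *On the bound states of Schrödinger operators with δ-interactions on conical surfaces*, Comm. Partial Differential Equations 41 (2016).

[LR] Z. Lu, J. Rowlett, *On the discrete spectrum of quantum layers*, arXiv:1110.6807.

[M] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge University Press, 2012.

[OP] T. Ourmières-Bonafos, K. Pankrashkin, *Discrete spectrum of interactions concentrated near conical surfaces*, Appl. Anal. 97 (2018).

[S] L. Simon, *Existence of surfaces minimizing the Willmore functional*, Comm. Anal. Geom. 1 (1993).

[W] B. White, *Complete surfaces of finite total curvature*, J. Differential Geom. 26 (1987). See also S. Müller, V. Šverák, *On surfaces of finite total curvature*, J. Differential Geom. 42 (1995).

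[Z] J. Zhu, *Rigidity results for complete manifolds with nonnegative scalar curvature*, J. Differential Geom. 125 (2023).
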